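\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\hrule
\begin{center}
\Large\bfseries\sffamily Chaotic Particle Paths beneath Irrotational Water Waves
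\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\hrule
\bigskip

\begin{abstract}
We study the motion of fluid particles beneath exact, irrotational, doubly periodic travelling waves over a flat bed. For every gravity, every finite depth and every positive surface tension, we construct arbitrarily small waves that carry particles between the bed and the surface: any sufficiently slow depth history is followed, to a prescribed accuracy and for all time, by some particle. The stroboscopic map of such a wave has positive topological entropy, and uncountably many particles have no Stokes drift velocity. The waves are oblique Stokes waves interrupted by widely spaced defects, which arise from a resonant triad with frequencies in the ratio $1:2:3$. Each defect displaces particles vertically, by an amount that we compute in closed form at leading order, while the Stokes drift between defects shears their phases. We evaluate the displacement for short waves and in shallow water.
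\end{abstract}

\tableofcontents

\section{Introduction and summary of results}

A particle moved by a periodic wave does not usually return to its starting point. Beneath a two-dimensional irrotational water wave it stays on one streamline and advances with a definite mean velocity, the Stokes drift \cite{Stokes,Ursell,Constantin}. Oblak and Kozyreff \cite{OK} found a geometric counterpart of this effect in the KdV equation. Their particles move on a line, the stroboscopic motion is given by a circle diffeomorphism $F$, and the drift is the rotation number of $F$. For generic uniformizable waves it splits into dynamical, Berry and anomalous phases. Stokes drift was one of their main motivations, but they point out that their equation of motion is not that of a particle in water.

This paper asks how much of that orderly picture holds for the exact equations of water waves in three dimensions. Does each particle beneath a periodic wave have a drift velocity? Does it at least remain near its initial depth, when the wave is small and has no vorticity? We show that the answer to both questions is no.

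Doubly periodic irrotational waves have a long existence theory \cite{Reeder,Groves,Iooss}, surveyed in \cite{Survey}, whereas rigorous work on particle paths mostly concerns two-dimensional waves. Recently Nilsson, Wahl\'en and Weber \cite{NWW} constructed three-dimensional waves with vorticity whose fluid domain is foliated by invariant tori. Chaotic paths have been observed numerically beneath superposed linear waves \cite{Bohr}, and drift in third-order wave theory is studied numerically in \cite{Stuhlmeier}. Chaos has been proved for steady Euler flows of Beltrami type \cite{Beltrami}, which have non-zero vorticity. We know of no earlier proof of chaotic particle motion, or of transport across the depth, beneath an exact irrotational water wave.

\paragraph{Summary of results.} In the frame of the wave, the fluid occupies $-h<z<\eta(x,y)$ and has velocity $u=(c,0)+\nabla\phi$, where $c=(c_1,c_2)\in\RR^2$. With gravity $g$ and surface tension $\sigma$, the equations are
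\be
\begin{gathered}
\Delta\phi=0,\qquad \phi_z=0\ \text{ at }z=-h,\qquad u\cdot(-\nabla\eta,1)=0\ \text{ at }z=\eta,\\
\tfrac12|u|^2+g\eta-\sigma\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}=\tfrac12|c|^2\ \text{ at }z=\eta.
\end{gathered}
\label{WW}
\ee
A solution is \emph{doubly periodic} if $\eta$ and $u$ are invariant under a lattice of horizontal translations. Particles follow the integral curves $(x(t),y(t),z(t))$ of $u$, and their drift velocity is the limit of $(x(t),y(t))/t-c$ as $t\to+\infty$, if that limit exists. Our waves have $u_1>0$ and one period along the $y$-axis. Following particles from $x=0$ across one cell then defines a diffeomorphism $F$ of a compact annulus. It plays the role of the stroboscopic map of \cite{OK}.

\begin{theorem}\label{main}
Let $g\geq0$, $h>0$, $\sigma>0$ and $\delta>0$. There are $c\in\RR^2$, $\nu>0$ and a smooth doubly periodic solution of \eqref{WW}, with $|\eta|+|\nabla\eta|+|\nabla\phi|<\delta$ and $u_1>0$, such that:
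\begin{enumerate}
\item[(i)] For every function $z_*:\RR\to[-h,0]$ with Lipschitz constant at most $\nu$, some particle satisfies $|z(t)-z_*(x(t))|<\delta$ for all $t\in\RR$.
\item[(ii)] A set of particles of positive volume visits both layers $z>-\delta$ and $z<-h+\delta$ at arbitrarily late times.
\item[(iii)] $F$ has a compact invariant set which factors onto the full shift on two symbols. Its topological entropy is therefore at least $\log2$.
\item[(iv)] For uncountably many particle paths, $x(t)/t$ has no limit as $t\to+\infty$.
\end{enumerate}
If $0<gh^2<3\sigma$, one can choose $c$ independently of $\delta$, with $|c|$ arbitrarily close to $\sqrt{gh}$.
\end{theorem}

The wave is a two-dimensional Stokes wave of amplitude $\eps$, interrupted by straight defects a distance $2L$ apart. Let $d$ be the mean height of a particle. We shall find, schematically,
\be
\underbrace{d\mapsto d+\text{const}\cdot\eps^2\,W(d)\sin ly}_{\text{across a defect}},
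\qquad
\underbrace{y\mapsto y+2Lc_2\cT(d)}_{\text{between defects}},
\label{scheme}
\ee
where $W$ is the explicit function \eqref{W} and $\cT$ is strictly increasing. The point of the construction is that $L$ can be sent to infinity \emph{at fixed amplitude}. However small $\eps$ is, $F$ then behaves like a standard map with a large parameter. This avoids the exponentially small separatrix splittings that usually make chaos hard to detect near a uniform flow.

\paragraph{Plan of the paper.} Section \ref{sTriad} defines admissible triads and the function $W$. Section \ref{sWave} constructs the waves. Section \ref{sPart} makes \eqref{scheme} precise and proves a general result, Theorem \ref{gen}, valid on any interval where $W\neq0$. Section \ref{sEx} evaluates $W$ in two regimes and completes the proof of Theorem \ref{main}. Section \ref{sEnd} discusses limitations. Appendix \ref{app} reduces \eqref{WW} to an ordinary differential equation.

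\section{Resonant triads and vertical drift}
\label{sTriad}

This section is algebraic. We compute the few coefficients of the Stokes expansion that will be needed; their relation to exact solutions is established in Lemma \ref{red} below.

\subsection{Admissible triads}

For a horizontal wave vector $k$ of length $\kappa$, put
\begin{gather*}
S=g+\sigma\kappa^2,\qquad T=\kappa\tanh\kappa h,\qquad\omega=c\cdot k,\\
m=S-\frac{\omega^2}{T},\qquad p=\frac{\omega k}{T},\qquad C_k(z)=\frac{\cosh\kappa(z+h)}{\cosh\kappa h}.
\end{gather*}
If $m(k)=0$, then $\eta=E$, $\phi=i(\omega/T)C_kE$ with $E=e^{ik\cdot(x,y)}$ solves the linearized problem. To second order, the surface conditions at $z=0$ read
\[
c\cdot\nabla\eta-\phi_z=-\dv(\eta\nabla_{x,y}\phi),\qquad
c\cdot\nabla_{x,y}\phi+g\eta-\sigma\Delta\eta=-\eta\,c\cdot\nabla_{x,y}\phi_z-\tfrac12|\nabla\phi|^2.
\]
Two linear waves $k',k''$ therefore force terms $\eta=aE'E''$ and $\phi=ibC_kE'E''$ at $k=k'+k''$, where $\omega a-Tb=P$ and $Sa-\omega b=Q$ with
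\[
P=k\cdot(p'+p''),\qquad Q=\omega'^2+\omega'\omega''+\omega''^2-p'\cdot p''.
\]
Both $P$ and $Q$ are halved for the interaction of a wave with itself. Hence
\be
m(k)\,a=Q-\frac{\omega P}{T},\qquad b=\frac{\omega Q-SP}{ST-\omega^2}.
\label{bound}
\ee

A \emph{triad} consists of $c$ and three wave vectors $k_j=(\xi_j,l_j)$ such that
\[
k_3=k_1+k_2,\quad l_1=0,\quad l_2=l_3=l>0,\quad\xi_1>0,\quad m(k_j)=0,\quad\omega(k_j)=j\mu
\]
for some $\mu>0$. In particular $c_1>0$. Since $p$ is even in $k$, the forcing $Q-\omega P/T$ takes the same value for the three pairs $(k_1,k_2)$, $(k_3,-k_1)$ and $(k_3,-k_2)$, namely
\be
\Gamma=7\mu^2-p_1\cdot p_2-p_1\cdot p_3-p_2\cdot p_3,\qquad p_j=p(k_j).
\label{Gamma}
\ee
Write $m_j=\partial_\xi m(k_j)$. We call the triad \emph{admissible} if
\begin{enumerate}
\item[(A1)] $c_1^2>gh$, $c_2\neq0$ and $\Gamma\neq0$;
\item[(A2)] the only zeros of $m(\xi,nl)$ with $\xi\in\RR$ and integer $n\geq1$ are $k_2$ and $k_3$, and $m_2<0<m_3$.
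\end{enumerate}
The line $n=0$ needs no further condition. The partial fraction expansion of $\coth$ shows that $m(\xi,0)=g+\sigma\xi^2-c_1^2\xi\coth h\xi$ is convex in $\xi^2$, and (A1) makes it negative at $\xi=0$. Its only real zeros are thus $\pm\xi_1$, and $m_1>0$.

\subsection{The vertical drift}
\label{sW}

The wave vector
\[
q=k_2-2k_1
\]
has zero frequency, $\omega(q)=0$. A particle therefore feels the product $\bar E_1^2E_2$ as a steady forcing. To find its effect, consider a formal solution of \eqref{WW} that starts with $\eta=\bar E_1+E_2$, and discard all monomials that do not divide $\bar E_1^2E_2$. Label the monomials $\bar E_1$, $E_2$, $\bar E_1^2$, $\bar E_1E_2$ as $M_\alpha$ with $\alpha=1,2,11,12$. Their wave vectors are
\[
n_1=-k_1,\qquad n_2=k_2,\qquad n_{11}=-2k_1,\qquad n_{12}=k_2-k_1,
\]
and their frequencies $\omega_\alpha$ are $-\mu$, $2\mu$, $-2\mu$, $\mu$. With $C_\alpha=C_{n_\alpha}$, the potential is
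\[
\phi=\sum_\alpha ib_\alpha C_\alpha M_\alpha+ib_qC_q\bar E_1^2E_2.
\]
Here $b_1=-\mu/T(k_1)$ and $b_2=2\mu/T(k_2)$. The coefficients $b_{11}$ and $b_{12}$ are given by \eqref{bound}, whose denominators are non-zero by admissibility.

\paragraph{Removing the oscillations.} We look for $Z=z+\sum Z_\alpha(z)M_\alpha$ such that $u\cdot\nabla Z$ has no terms of degree one or two. If $f(z)$ multiplies a monomial with wave vector $n$, write $D_\alpha f=b_\alpha\big(C_\alpha'f'-(n_\alpha\cdot n)C_\alpha f\big)$. The solution is
\[
Z_\alpha=-\frac{b_\alpha C_\alpha'}{\omega_\alpha}\quad(\alpha=1,2,11),\qquad
Z_{12}=-\frac{b_{12}C_{12}'}{\mu}+Y,\qquad Y=-\frac{D_1Z_2+D_2Z_1}{\mu},
\]
where we used $D_1Z_1=0$. What remains is
\be
u\cdot\nabla Z=iW(z)\,\bar E_1^2E_2,\qquad W=W_0+b_qC_q',
\label{resid}
\ee
with $W_0=D_1Z_{12}+D_{12}Z_1+D_2Z_{11}+D_{11}Z_2$. Explicitly,
\be
W_0=D_1Y+\Pi_{11,2}+\Pi_{1,12},\qquad
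\Pi_{\alpha,\beta}=\frac{b_\alpha b_\beta}{\omega_\beta}\Big[(n_\alpha\cdot q)C_\alpha C_\beta'-(n_\beta\cdot q)C_\alpha'C_\beta\Big].
\label{W0}
\ee

\paragraph{The surface condition.} The third-order coefficient $b_q$ is fixed by the fact that the surface is invariant. Let $Z^s=Z|_{z=\eta}$. By the kinematic condition, \eqref{resid} becomes $(u_1,u_2)\cdot\nabla Z^s=iW(0)\bar E_1^2E_2$ on the surface. As $\omega_\alpha\neq0$, the terms of $Z^s$ of degrees one and two vanish in turn. In degree three, $\omega(q)=0$ then gives $W(0)=0$. Hence
\be
\boxed{\;W(z)=W_0(z)-W_0(0)\,\frac{\sinh|q|(z+h)}{\sinh|q|h}.\;}
\label{W}
\ee

\section{Stokes waves with periodic defects}
\label{sWave}

We now fix an admissible triad and construct exact waves. Following the method of spatial dynamics \cite{Kirch,Groves}, we impose the period $2\pi/l$ in $y$ and treat $x$ as a time variable.

\subsection{Reduced dynamics}

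Flatten the fluid domain by $z=s+(1+s/h)\eta$, with $s\in[-h,0]$. For $A\in\CC^3$, write $A_\perp=(A_2,A_3)$ and, from now on, $E_j=A_je^{il_jy}$. Assign the wave vector $k_j$ to $A_j$ and $E_j$, and $-k_j$ to their conjugates. This rule extends additively to monomials. The following lemma is proved in appendix \ref{app}.

\begin{lemma}\label{red}
For every small $\rho>0$ there is a Lipschitz vector field $\cV$ on $\{|A|\leq\rho\}$ such that each solution of $A'=\cV(A)$ gives a smooth solution of \eqref{WW} over the same $x$-interval, with $\eta$ and $\phi$ periodic in $y$. The values of $\eta$, $\nabla\eta$ and $u$ at $(x,y,s)$ depend on $x$ only through $A(x)$, and are uniformly Lipschitz in $A$. All constants are independent of $\rho$, and the following hold.
\begin{enumerate}
\item[(a)] The rotations $A_\perp\mapsto e^{i\theta}A_\perp$ and the reversal $A(x)\mapsto\bar A(-x)$ preserve solutions. They correspond respectively to translations in $y$ and to $(x,y,\phi)\mapsto(-x,-y,-\phi)$.
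\item[(b)] Up to a remainder of size $O(\rho^3)$ with Lipschitz constant $O(\rho^2)$,
\[
\cV(A)=i(\xi_1A_1,\xi_2A_2,\xi_3A_3)+i\Gamma\Big(\frac{A_3\bar A_2}{m_1},\frac{A_3\bar A_1}{m_2},\frac{A_1A_2}{m_3}\Big).
\]
\item[(c)] Up to uniform errors $O(\rho^4)$, the component $\cV_j$ is a cubic polynomial whose monomials have wave vector $k_j$, while $\eta$ and $u$ are cubic polynomials in $E,\bar E$. For $u$ this holds at fixed $z\leq0$ in the fluid, with coefficients smooth on $[-h,0]$. These polynomials are independent of $\rho$, solve \eqref{WW} formally through degree three, and start with $\eta=\sum_j(E_j+\bar E_j)$.
\end{enumerate}
\end{lemma}

By (a), the plane $A_\perp=0$ is invariant and describes waves independent of $y$. Set
\[
A_j=\eps r_je^{i\xi_jx}a_j(X),\quad X=\eps x,\quad
(r_1,r_2,r_3)=\Gamma^{-1}\big(\sqrt{|m_2|m_3},\sqrt{m_1m_3},\sqrt{m_1|m_2|}\big).
\]
Take $\rho$ to be a fixed multiple of $\eps$, so large that $|a|\leq4$ implies $|A|<\rho$. In that region, with primes denoting $\dd/\dd X$,
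\be
a_1'=ia_3\bar a_2+O(\eps),\qquad a_2'=-ia_3\bar a_1+O(\eps|a_\perp|),\qquad a_3'=ia_1a_2+O(\eps|a_\perp|).
\label{three}
\ee
Without the errors, these are the classical three-wave equations \cite{McG}. They conserve $J=|a_3|^2-|a_2|^2$ and $H=\re(a_1a_2\bar a_3)$, and they have the solution
\be
a^0(X)=(i\tanh X,\ \sech X,\ \sech X).
\label{defect}
\ee
This is the defect: a wave with wave vector $k_1$ whose amplitude passes through zero inside a strip, where the other two waves take over.

\subsection{Arbitrarily long periods}

\begin{lemma}\label{waves}
For every small $\eps$ there are numbers $L_N\to\infty$ and solutions $A^N$ on $\RR$, with $|a^N|\leq4$ and $A^N(-x)=\bar A^N(x)$, such that $A^N(\cdot+2L_N)$ is a rotation of $A^N$. Moreover:
\begin{enumerate}
\item[(a)] $|a^N_\perp(X)|\leq Ce^{-|X|/4}$ for $|X|\leq\eps L_N$, with $C$ independent of $\eps$ and $N$;
\item[(b)] $a^N\to a^0$ on bounded $X$-intervals as $\eps\to0$, uniformly in $N$;
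\item[(c)] for fixed $\eps$ there is a non-trivial closed orbit $\cO$ in the plane $A_\perp=0$ such that $\sup_{R\leq|x|\leq L_N}\operatorname{dist}(A^N(x),\cO)\to0$ as $R,N\to\infty$.
\end{enumerate}
\end{lemma}

The corresponding waves are doubly periodic, with periods $(0,2\pi/l)$ and $(2L_N,y_N)$ for some $y_N$. The orbit $\cO$ is a Stokes wave. We prove the lemma by shooting, using Wa\.zewski's retraction argument.

\paragraph{Motion near the plane.} Where $\frac12\leq|a_1|\leq2$, put
\[
e=-\frac{ia_1}{|a_1|},\qquad\alpha_\pm=a_3\pm ea_2,\qquad\tau=\frac{\alpha_-}{\alpha_+}.
\]
Equations \eqref{three} give
\[
\alpha_\pm'=\mp|a_1|\alpha_\pm\pm e'a_2+O(\eps|a_\perp|),\qquad
\frac{e'}{ie}=\frac{\im(\alpha_-\bar\alpha_+)}{2|a_1|}+O(\eps).
\]
As long as $|\tau|\leq1$, it follows that
\be
\alpha_+'=\big(-|a_1|+O(|\alpha_+|^2+\eps)\big)\alpha_+,\qquad
\tau'=\big(2|a_1|+O(|\alpha_+|^2)\big)\tau+O(\eps).
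\label{ric}
\ee

We also need to control $|a_1|$ for arbitrarily long times. In the plane $A_\perp=0$ one has $\dd A_1/\dd x=i\xi_1A_1+O(\eps^3)$. Each planar orbit through the annulus $\frac13\leq|a_1|\leq3$ meets the real axis twice, so it is closed by reversibility. Let $G(A_1)$ be the value of $|a_1|$ where the planar orbit of $A_1$ meets the positive real axis. The crossing is transverse, so $G$ is a uniformly Lipschitz function of $A_1/\eps$, and $G=|a_1|+O(\eps^2)$. Off the plane, $\cV_1$ differs from its planar value by $O(\eps|A_\perp|)$. Hence, almost everywhere along any solution,
\be
|\dd G/\dd X|\leq C|a_\perp|.
\label{Gest}
\ee

\paragraph{Shooting.} Consider the real initial data $a(0)=(t_1,1,1+t_2)$, with $t$ in the disc $|t|\leq\sqrt\eps$. Fix $X_1$ large and then take $\eps$ small. At $X_1$, the modulus $|a_1|$ is close to $1$ and $\alpha_+$ is close to $2\sech X_1$. On $[0,X_1]$ the quantities $J$ and $H$ change by $O(\eps)$. The identity $\alpha_-\bar\alpha_+=J+2iH/|a_1|$ therefore yields
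\be
\tau(X_1)=\tfrac12\cosh^2\!X_1\,(t_2+it_1\coth X_1)+O(\eps).
\label{tau1}
\ee
Let $X_*(t)\in(X_1,\infty]$ be the first time after $X_1$ at which $|\tau|=1$. By \eqref{ric}, \eqref{Gest} and a continuity argument, on $[X_1,X_*)$ the modulus $|a_1|$ stays close to $1$ and
\be
0<|\alpha_+(X)|\leq|\alpha_+(X_1)|\,e^{-(X-X_1)/4}.
\label{decay}
\ee
On the same interval $|\tau|'\geq\frac12|\tau|-C\eps$. The circle $|\tau|=1$ is thus crossed transversally, and $X_*$ is continuous as a map into $(X_1,\infty]$.

For $|t|=\sqrt\eps$, eq.\ \eqref{tau1} gives $|\tau(X_1)|\gg\eps$. Then $|\tau|$ increases and $X_*$ is finite. By \eqref{tau1} and homotopy, the map $t\mapsto\tau(X_*(t))$ has degree $\pm1$ on the boundary of the disc. It cannot extend to a continuous circle-valued map on the disc, so $X_*=\infty$ somewhere. Move along a segment from the boundary towards such a point, and let $t_\infty$ be the first point at which $X_*=\infty$.

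\paragraph{Closing the orbit.} As $t\to t_\infty$ along the segment, $L=X_*(t)/\eps$ tends continuously to infinity. Beyond $X_1$, the argument of $A_1$ grows at the rate $\xi_1+O(\eps)$ in $x$. There are therefore $t_N\to t_\infty$ for which $A_1(L_N)$ is real. The condition $|\tau|=1$ says that $\re(a_3\overline{ea_2})=0$, that is, that $A_3\bar A_1\bar A_2$ is real. So $A_3\bar A_2$ is real at $L_N$, and $A(L_N)$ is a rotation of a real vector.

By Lemma \ref{red}(a) and uniqueness, the solution extends by reflection at $x=0$ and at $x=L_N$. The two reflections compose to a translation by $2L_N$ combined with a rotation. Property (a) follows from \eqref{decay}, and (b) from Gronwall's inequality. Along the solution with data $t_\infty$, the function $G$ has a limit $G_\infty$ by \eqref{Gest} and \eqref{decay}. Let $\cO$ be the planar orbit $G=G_\infty$. On $[R,L_N]$, the function $G(A_1^N)$ varies by $O(e^{-\eps R/4})$, and at $x=R$ it converges as $N\to\infty$ to its value for $t_\infty$. This gives (c).\hfill$\blacksquare$

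\section{Particle motion and symbolic dynamics}
\label{sPart}

We now follow particles beneath the waves of Lemma \ref{waves}, writing $L=L_N$. We first justify the two parts of \eqref{scheme} and then combine them. Throughout, $I\subset(-h,0)$ is a fixed compact interval of positive length.

\subsection{Crossing a defect}

In the coordinates $(x,y,s)$, particle paths are the integral curves of
\be
U=\big((1+\eta/h)u_1,\ (1+\eta/h)u_2,\ u_3-(1+s/h)(u_1,u_2)\cdot\nabla\eta\big)=(c,0)+O(\eps).
\label{U}
\ee
This field is divergence-free and tangent to $s=0$ and $s=-h$. Let $\langle U\rangle$ be its average over $y$, and define the \emph{mean height}
\[
d(x,s)=-h+\frac1{c_1}\int_{-h}^s\langle U_1\rangle(x,s')\,\dd s'.
\]
It is even and $2L$-periodic in $x$, with $d=z+O(\eps)$, $\partial_sd=1+O(\eps)$ and $\partial_xd=-\langle U_3\rangle/c_1$. In particular $\langle U\rangle\cdot\nabla d=0$. Since $U-\langle U\rangle=O(|A_\perp|)$, every particle satisfies
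\be
|\dd d/\dd x|\leq C\eps e^{-\eps|x|/4}\qquad(|x|\leq L).
\label{dcons}
\ee
Let $\cS$ be the annulus $\{x=0\}$, with $y$ taken modulo $2\pi/l$. For $P\in\cS$, let $d_\pm(P)$ be the values of $d$ at $x=\pm L$ on the path through $P$. The map $F$ follows this path to $x=2L$ and subtracts the period $(2L,y_N)$. Thus
\be
d_-\circ F=d_+.
\label{match}
\ee

\begin{lemma}\label{kick}
Suppose that $L\geq\eps^{-3/2}$, and let $P\in\cS$ have $y$-coordinate $y_0$ and $d_-(P)\in I$. Then $z=d_-+O(\eps)$ along its path for $|x|\leq L$, and
\be
\boxed{\;d_+-d_-=\frac{\pi r_1^2r_2}{c_1}\,\eps^2\,W(d_-)\sin ly_0+o(\eps^2)\;}
\label{kickeq}
\ee
as $\eps\to0$, uniformly in $P$ and $N$.
\end{lemma}

\begin{proof}
Insert the polynomials of Lemma \ref{red}(c) in the operator $u\cdot\nabla$. On a term $f(z)M$, where $M$ is a monomial in $E,\bar E$ with wave vector $k$, it acts as multiplication by $i\omega(k)$, up to terms of higher degree. Proceeding degree by degree, we find a real-valued cubic polynomial $Z=z+O(|A|)$ such that, through degree three, $u\cdot\nabla Z$ contains only monomials of zero frequency. We put no such monomials in $Z-z$. Those of positive degree at most three are $|A_j|^2$, $A_1A_2\bar A_3$, $\bar E_1^2E_2$ and their conjugates.

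By reversibility, $u_1$ and $u_2$ have real coefficients, while $u_3$ and $\cV$ have imaginary ones. So $Z$ has real coefficients and $u\cdot\nabla Z$ has imaginary ones. As $u\cdot\nabla Z$ is real-valued, the terms $|A_j|^2$ are absent.

Next, each divisor of $\bar E_1^2E_2$ is the only monomial of at most its own degree with its wave vector. Indeed, a monomial with wave vector $j_1k_1+j_2k_2$ has degree at least $j_2-j_1$, with equality only if all its factors are $\bar E_1$ or $E_2$. Differentiation preserves wave vectors and does not lower degrees. The variation of the amplitudes therefore does not affect the coefficients of these divisors, and section \ref{sW} applies to them. For $z$ near $I$ we obtain, with some smooth real function $W_1$,
\be
\frac{\dd Z}{\dd t}=W_1(z)\im(A_1A_2\bar A_3)-2W(z)\im(\bar E_1^2E_2)+O(\eps^4).
\label{Zdot}
\ee

Put $R=\eps^{-3/2}$. By \eqref{dcons}, the change of $d$ on $R\leq|x|\leq L$ is smaller than any power of $\eps$. On $|x|\leq R$, eq.\ \eqref{Zdot} shows that $Z$ changes by $O(\eps^{3/2})$. This proves $z=d_-+O(\eps)$.

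The phase $\vartheta=q\cdot(x,y)$ satisfies $\dot\vartheta=\re\sum_jf_j(z)E_j+O(\eps^2)$ for certain smooth $f_j$, because $c\cdot q=0$. After subtracting $\re\sum_jf_jE_j/(ij\mu)$ from $\vartheta$, the derivative is $O(\eps^2)$. Hence $\vartheta=ly_0+O(\eps^{1/2})$ for $|x|\leq R$.

Now integrate \eqref{Zdot} over $|x|\leq R$, using $\bar E_1^2E_2=\eps^3r_1^2r_2\bar a_1^2a_2e^{i\vartheta}$ and $\dd t=(1+O(\eps))\,\dd X/(\eps c_1)$. The remainder contributes $O(\eps^{5/2})$. Lemma \ref{waves}(a,b) and dominated convergence give
\[
\int\im(a_1a_2\bar a_3)\,\dd X\to\int_\RR\tanh X\sech^2\!X\,\dd X=0,
\]
\[
\int\bar a_1^2a_2\,\dd X\to-\int_\RR\tanh^2\!X\sech X\,\dd X=-\frac\pi2.
\]
So the change of $Z$ equals the right-hand side of \eqref{kickeq}.

At $x=\pm R$, the amplitude $A_\perp$ is smaller than any power of $\eps$, and $A_1(-R)=\bar A_1(R)$. Up to such errors, $Z$ is therefore the same function of $z$ alone at both ends, with derivative $1+O(\eps)$. The same is true of $d$. Their changes thus agree up to $O(\eps^3)$.
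\end{proof}

\subsection{Stokes drift as a twist}

Fix $\eps$. Beneath the Stokes wave $\cO$, the function $d$ labels the streamlines of the planar flow $(u_1,u_3)$, and $u_2=c_2$. Let $\cT(d)$ be the mean travel time per unit of $x$ on the streamline $d$.

The function $\cT$ is strictly increasing. This is classical \cite{Ursell}, and the proof is short. As $u_1>0$, the complex potential $f=\varphi+i\psi$ of the planar flow, with $\psi=c_1(d+h)$, maps the fluid conformally onto a strip. The derivative of its inverse is periodic, say $\sum_n\gamma_ne^{in\lambda f}$. It is real on the bed, so $|\gamma_{-n}|=|\gamma_n|$. Since $\dot\varphi=u_1^2+u_3^2$, Parseval's identity gives the time needed to cross one wavelength:
\[
\int_0^{2\pi/\lambda}\Big|\sum_n\gamma_ne^{in\lambda f}\Big|^2\dd\varphi=\frac{2\pi}{\lambda}\sum_n|\gamma_n|^2\cosh2n\lambda\psi.
\]
The wave is not flat, so this is strictly increasing in $\psi\geq0$.

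Let $\Delta t(P)$ and $\Delta y(P)$ be the increments of $t$ and $y$ along the path of $P\in\cS$ between $x=0$ and $x=2L$. We claim that, as $N\to\infty$,
\be
\boxed{\;\Delta t=2L\big(\cT(d_+)+o(1)\big),\qquad\Delta y=2L\big(c_2\cT(d_+)+o(1)\big),\;}
\label{twist}
\ee
uniformly for $d_+(P)\in I$. To see this, cut $[R,2L-R]$ into wavelengths of $\cO$. On each piece, by Lemma \ref{waves}(c) and Gronwall's inequality, $A^N$ is uniformly close to a solution on $\cO$ when $R$ and $N$ are large. By \eqref{dcons} and periodicity, $d$ is uniformly close to $d_+$ there. The integrals of $1/u_1$ and $u_2/u_1$ along the piece are thus close to those on the Stokes streamline $d_+$. The leftover part of $[0,2L]$ contributes $O(R)$. Letting $N\to\infty$ and then $R\to\infty$ proves \eqref{twist}.

\subsection{Prescribing the depth}

\begin{theorem}\label{gen}
Consider an admissible triad whose function $W$ has no zero in $I$. For every $\delta>0$ there is a wave with this $c$ that satisfies the bounds of Theorem \ref{main}, its statements (iii) and (iv), and its statement (i) for functions $z_*$ with values in $I$.
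\end{theorem}

The argument is of the kind used for anti-integrable limits \cite{Aubry} and topological horseshoes \cite{Kennedy}. It requires no control on derivatives of $F$.

\begin{proof}
Fix $\eps$ small. By Lemma \ref{kick} there is $\gamma>0$, of order $\eps^2$ and independent of $N$, with the following property. When $d_-\in I$, one has $d_+-d_-\geq\gamma$ on one of the two lines $\sin ly=\pm1$, and $d_+-d_-\leq-\gamma$ on the other. Divide $I$ into at least three consecutive closed intervals $I_1,I_2,\dots$ of equal length $\gamma'\leq\gamma/3$.

Call a path in $\cS$ an \emph{$i$-path} if $d_+$ maps it onto $I_i$ and a continuous lift of $y$ varies by at most $2\pi/l$ along it. Any vertical segment from the bed to the surface contains an $i$-path for every $i$, since $d_+$ runs from $-h$ to $O(\eps)$ along it. We claim that, for large $N$, \emph{the image under $F$ of an $i$-path contains a $j$-path whenever $|j-i|\leq2$}.

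Indeed, $\cT$ takes different values at the two ends of $I_i$, and $c_2\neq0$. By \eqref{twist}, the lift of $y$ varies by more than $4\pi/l$ along the image. The image thus contains a subpath that joins two consecutive lines $\sin ly=\pm1$ and stays between them. On this subpath $d_-\in I_i$, by \eqref{match}. At one end $d_+\geq\min I_i+3\gamma'$, and at the other $d_+\leq\max I_i-3\gamma'$. So $d_+$ crosses $I_j$, and a further subpath is a $j$-path.

Fix such an $N$. Let $(i_n)_{n\in\ZZ}$ be any sequence of indices with $|i_{n+1}-i_n|\leq2$. Iterating the claim, we can satisfy any finite number of the conditions
\be
d_+(F^nP)\in I_{i_n},\qquad n\in\ZZ.
\label{itin}
\ee
They define closed subsets of the compact annulus $\cS$, so some $P$ satisfies them all.

For (i), take $\nu=\gamma'/2L$ and choose $i_n$ with $z_*(2nL)\in I_{i_n}$. By Lemma \ref{kick} and \eqref{itin}, the particle satisfies $z-z_*(x)=O(\eps)$ everywhere. The size of the wave is also $O(\eps)$.

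For (iii), consider the compact invariant set on which $d_+\circ F^n\in I_1\cup I_3$ for all $n$. The intervals $I_1$ and $I_3$ are disjoint, so the itinerary is a continuous map to $\{1,3\}^\ZZ$. It is onto by \eqref{itin}.

For (iv), note that $\cT(I_1)$ and $\cT(I_3)$ are disjoint compact intervals. By \eqref{twist}, we may take $N$ so large that $\Delta t\leq t'$ when $d_+\in I_1$ and $\Delta t\geq t''$ when $d_+\in I_3$, with $t'<t''$. Choose an itinerary made of alternating blocks of $1$'s and $3$'s, such that the ratio of each block's length to the total length of the preceding blocks tends to infinity. The mean time per period then has lower limit at most $t'$ and upper limit at least $t''$. Hence $x(t)/t$ does not converge. There are uncountably many such itineraries, even up to shifts.
\end{proof}

\section{Short waves and shallow water}
\label{sEx}

It remains to find admissible triads and to locate the zeros of $W$. Given $\mu$, the lengths $\kappa_j=|k_j|$ are determined by $ST=j^2\mu^2$, since $ST$ increases with $\kappa$. If $\kappa_3<\kappa_1+\kappa_2$, they determine the triangle $k_3=k_1+k_2$, and $c$ follows from $c\cdot k_1=\mu$ and $c\cdot k_2=2\mu$. We examine the limits of large and small $\mu$.

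\subsection{Short waves}

Let $g\geq0$, $h>0$ and $\sigma>0$ be arbitrary. Pass to units in which $\kappa_1=\sigma=1$. This replaces $h$ by $\kappa_1h$ and $g$ by $g/(\sigma\kappa_1^2)$. As the wavelength tends to zero, we thus have $h\to\infty$, $g\to0$ and $gh\to0$.

In the limit $S=\kappa^2$, $T=\kappa$, $\mu=1$ and $\kappa_j=j^{2/3}$. All quantities are explicit algebraic numbers, which we give rounded:
\begin{gather*}
\xi_2=\tfrac12(3^{4/3}-2^{4/3}-1)=0.4035,\qquad l=1.5353,\qquad c=(1,\,1.0399),\\
|n_{12}|=1.6471,\qquad|q|=2.2150,\qquad\Gamma=7-0.508-2.024-5.312=-0.844.
\end{gather*}
So (A1) holds near the limit.

\paragraph{Other resonances.} In the limit, a zero of $m$ satisfies $\kappa^{3/2}=|c\cdot k|$. Hence $\kappa\leq|c|^2<2.09<2l$, which excludes $n\geq2$. For $n=1$, the inequality $c\cdot k<0$ would force $\kappa^2>(c_2^2+1)l^2>4.9$, so it is excluded too. The remaining equation $(\xi^2+l^2)^{3/4}-\xi-c_2l=0$ has a strictly convex left-hand side. Its only roots are $\xi_2<\xi_3$, and $m_2<0<m_3$. For $n\neq0$, the function $m$ converges in $C^1$ on bounded sets and is uniformly positive at large $\kappa$. Thus (A2) also holds near the limit.

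\paragraph{Vertical drift.} In the limit, \eqref{bound} gives
\[
b_1=-1,\qquad b_2=2^{1/3},\qquad b_{11}=\tfrac32,\qquad
b_{12}=\frac{2.4917-2.7129\times2.0699}{3.4685}=-0.901.
\]
Put $s_1=\kappa_2+\xi_2=1.9909$ and $s_2=|n_{12}|+\xi_2-1=1.0506$. Since $C_k\to e^{\kappa z}$, the function \eqref{W0} converges locally uniformly to
\be
s_1(b_2-1)(2b_{11}-s_1)\,e^{\lambda_1z}+s_2b_{12}(|n_{12}|-1)\,e^{\lambda_2z}
=0.522\,e^{\lambda_1z}-0.612\,e^{\lambda_2z},
\label{deep}
\ee
where $\lambda_1=2+\kappa_2\to3.587$ and $\lambda_2=1+|n_{12}|\to2.647$. In particular $W_0(0)\to-0.090\neq0$.

At finite $h$, eq.\ \eqref{W0} expresses $W_0$ as a finite sum, with bounded coefficients, of terms $e^{-\lambda_ih}\sinh\lambda(z+h)$ with $0\leq\lambda\leq\lambda_i$ and $i=1,2$. Near the limit $\lambda_1>\lambda_2>|q|$, and
\[
\sinh\lambda_it\leq\frac{\lambda_i}{|q|}\,e^{(\lambda_i-|q|)t}\sinh|q|t\qquad(t\geq0).
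\]
Inserting this in \eqref{W}, we find, uniformly on $(-h,0]$,
\[
W(z)=\Big(-W_0(0)+O\big(e^{(\lambda_2-|q|)z}\big)\Big)\frac{\sinh|q|(z+h)}{\sinh|q|h}.
\]
In the original units, there is thus an absolute constant $D$ such that \emph{for all large $\kappa_1$, the triad is admissible and $W\neq0$ on $(-h,-D/\kappa_1]$}.

\paragraph{Proof of Theorem \ref{main}, (i)--(iv).} We may assume $\delta<h$. Choose $\kappa_1$ so large that $D/\kappa_1<\delta/2$. Apply Theorem \ref{gen} with accuracy $\delta/2$ and $I=[-h+\delta/2,-\delta/2]$. This gives (iii) and (iv), and it gives (i) upon projecting $z_*$ onto $I$. By (i), the open set of points whose forward paths visit both layers is not empty. The flow preserves volume on the compact period cell. By Poincar\'e recurrence, almost every point of that set returns to it at arbitrarily late times, which proves (ii).\hfill$\blacksquare$

\subsection{Shallow water}

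We now prove the last assertion of Theorem \ref{main}, which concerns the long-wave regime where KdV is derived. Choose units with $g=h=1$, assume $\varsigma=\sigma-\frac13>0$, and let $\mu\to0$. Here $ST=\kappa^2+\varsigma\kappa^4+O(\kappa^6)$, so $\kappa_j=j\mu-\frac12\varsigma j^3\mu^3+O(\mu^5)$. The triangle exists, since $\kappa_1+\kappa_2-\kappa_3\sim9\varsigma\mu^3$. This difference is also asymptotic to $l^2/12\mu$, whence
\[
l^2\sim108\varsigma\mu^4,\qquad c_1=1+\tfrac12\varsigma\mu^2+O(\mu^4),\qquad c_2l\sim30\varsigma\mu^3,\qquad|q|=O(\mu^2).
\]
Each $p_j$ tends to $(1,0)$, so $\Gamma\to-3$ and (A1) holds. Also $|c|\to1$.

\paragraph{Other resonances.} The ratio $ST/\kappa^2$ exceeds $1$ for all $\kappa>0$, because $\kappa\coth\kappa<1+\kappa^2/3$, and it tends to infinity with $\kappa$. A zero of $m$ satisfies $\kappa^2<ST=(c\cdot k)^2\leq(1+O(\mu^2))\kappa^2$. It thus has $\kappa=O(\mu)$ and makes an angle $O(\mu)$ with the $x$-axis. For $k=(\mu t,nl)$ with $n\geq1$, this bounds $n$, $|t|$ and $1/|t|$. On that range, $t^2m/(\varsigma\mu^2)$ converges in $C^1$ to
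\[
t^4-t^2-60nt+108n^2=108\big(n-\tfrac5{18}t\big)^2+\big(t^2-\tfrac{14}3\big)^2-\big(\tfrac{14}3\big)^2.
\]
A zero requires $t^2\leq28/3$ and $|n-5t/18|<0.45$, so $n<2$. For $n=1$ the polynomial is $(t-2)(t-3)(t^2+5t+18)$. This proves (A2) for small $\mu$.

\paragraph{Vertical drift.} Regard $W_0$ as an odd entire function of $\zeta=\mu(z+1)$; the following limits are locally uniform in $\zeta\in\CC$. We have $\mu b_1\to-1$ and $\mu b_2\to\frac12$, so $\mu Z_1\to-\sinh\zeta$ and $\mu Z_2\to-\frac12\sinh2\zeta$. Then $D_1Z_2\to\sinh3\zeta$ and $D_2Z_1\to-\sinh3\zeta$. Hence $\mu Y\to0$ and $D_1Y\to0$. Equation \eqref{bound} gives
\[
b_{11}\big(|n_{11}|^2-|n_2|^2\big)\sim3\mu,\qquad b_{12}\big(|n_1|^2-|n_{12}|^2\big)\sim3\mu.
\]
As $q=n_\alpha+n_\beta$, the bracket in \eqref{W0} equals
\[
\big(|n_\alpha|^2-|n_\beta|^2\big)C_\alpha C_\beta'+(n_\beta\cdot q)(C_\alpha C_\beta'-C_\alpha'C_\beta)
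=\big(|n_\alpha|^2-|n_\beta|^2\big)\big(C_\alpha C_\beta'+O(\mu^2)\big).
\]
Consequently $W_0\to\frac34\sinh4\zeta-\frac32\sinh2\zeta=6\zeta^3+O(\zeta^5)$, and the Taylor coefficients converge too. With $t=z+1$, the quotient in \eqref{W} is $t+O(\mu^4)(t^3-t)$. Using $|t^{2j+1}-t|\leq j|t^3-t|$ on $[0,1]$, we conclude that
\be
\boxed{\;W(z)=\big(6+o(1)\big)\,\mu^3\,z(z+1)(z+2)\;}
\ee
uniformly on $(-1,0)$. For any fixed small $\mu$, the function $W$ therefore has no zero between the bed and the surface. Theorem \ref{gen} applies to every $I$ with the same $c$, and the proof of Theorem \ref{main} is complete.

\section{Conclusion and outlook}
\label{sEnd}

In the reconstructed KdV equation \cite{OK}, all particles beneath a periodic wave share one drift velocity. Beneath a Stokes wave, each streamline has its own. We have shown that in three dimensions a particle need have neither a drift velocity nor a definite depth, even when the wave is steady, periodic, irrotational and arbitrarily small. No formula, geometric or otherwise, can therefore assign a Stokes drift to every particle beneath every periodic water wave.

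The result has several limitations. The transport is slow, and we have not estimated the period $2L$ or the rate $\nu$. We have not shown that Lyapunov exponents are positive, or that the drift fails to exist, on a set of positive volume; the latter is in fact ruled out by Birkhoff's ergodic theorem. For weak surface tension, our Stokes wavelength shrinks with $\delta$. The reason is that the short-wave limit of $W$ changes sign about $0.7$ wavelengths below the surface, and our argument does not decide whether particles cross that level.

Surface tension is essential to the construction: it provides the resonant triad and makes the reduced system finite-dimensional. It would be interesting to know whether pure gravity waves \cite{Iooss} can stir the fluid in the same way.

\appendix
\section{Reduction to three amplitudes}
\label{app}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

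Here we prove Lemma \ref{red}. Centre manifolds for oblique water waves were constructed by Groves and Haragus \cite{Groves}. We need only a Lipschitz version with a Taylor expansion, which we obtain directly by a fixed point argument in the spirit of Faye and Scheel \cite{Faye}.

\paragraph{Flattened equations.} Let $\TT=\RR/(2\pi/l)\ZZ$ and $\Sigma=\RR\times\TT\times(-h,0)$. Let $v=(v_h,v_3)$ be the gradient of $\phi$ in the coordinates $(x,y,s)$, and put $w=(v,\eta)$. Then $u_3=v_3/(1+\eta/h)$ and $(u_1,u_2)=c+v_h-(1+s/h)u_3\nabla\eta$. The flux \eqref{U} takes the form $U=(c,0)+v+\mathcal M\eta+\mathcal Y$, where $\mathcal M\eta=(c\eta/h,-(1+s/h)c\cdot\nabla\eta)$ and $\mathcal Y$ is nonlinear. Problem \eqref{WW} says that $v$ is a gradient on $\Sigma$ and that
\be
\begin{gathered}
\dv(v+\mathcal M\eta+\mathcal Y)=0,\qquad(v+\mathcal M\eta+\mathcal Y)_3\big|_{s=0,-h}=0,\\
c\cdot v_h|_{s=0}+g\eta-\sigma\Delta\eta=f.
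\end{gathered}
\label{lin}
\ee
Here $(\mathcal Y,f)=\cN(w)$ is a local expression that vanishes to second order. We measure $w$ in $H^3(\Sigma)^3\times H^4(\RR\times\TT)$ and $(\mathcal Y,f)$ in $H^3(\Sigma)^3\times H^2(\RR\times\TT)$. These Sobolev spaces are algebras, so $\cN$ is analytic near zero. Small solutions of this local regularity are classical, and they are smooth by Schauder estimates applied alternately to the mean curvature equation and to the Neumann problem.

For $\beta\geq0$, let $\|\cdot\|_\beta$ be the supremum over $j\in\ZZ$ of $e^{-\beta|j|}$ times the norm on $|x-j|<1$. If $w$ and $\tilde w$ are $O(\rho)$ in $\|\cdot\|_0$, then
\be
\|\cN(w)\|_0\leq C\rho^2,\qquad\|\cN(w)-\cN(\tilde w)\|_\beta\leq C\rho\|w-\tilde w\|_\beta.
\label{Nest}
\ee

\paragraph{The linear problem.} Treat $(\mathcal Y,f)$ as given and take Fourier transforms, with $k=(\xi,nl)$. Let $\cP(k)$ be the Helmholtz projection onto gradients, obtained by solving the Neumann problem for $\partial_s^2-k\cdot k$. The solution of \eqref{lin} is
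\be
\eta=\frac{f+c\cdot(\cP(k)\mathcal Y)_h|_{s=0}}{m(k)},\qquad v=-\cP(k)(\mathcal M\eta+\mathcal Y).
\label{symb}
\ee
The Neumann Green's function has simple poles at $k\cdot k=-(j\pi/h)^2$, $j\geq0$. The one at $k\cdot k=0$ has constant residue, and for $n=0$ it is cancelled in $\cP$ by a factor $\xi^2$. Hence $\cP$ is holomorphic in a strip $|\im\xi|\leq2\beta$, for some fixed small $\beta>0$. By the usual elliptic estimate, it is uniformly bounded there for the norm $\sum_{j\leq3}(1+|k|)^{3-j}\|\partial_s^j\cdot\|_{L^2}$. Also $|m|\geq\sigma|k|^2/2$ for large $|k|$ in the strip.

After decreasing $\beta$, the symbol \eqref{symb} is thus bounded between our spaces, apart from simple poles at $\pm k_j$. Let $e_j(y,s)$ be the linear wave with wave vector $k_j$ and $\eta=e^{il_jy}$. Define
\[
\ell_j(\xi)(\mathcal Y,f)=\frac{i}{m_j}\,e^{-(\xi-\xi_j)^2}\big[f+c\cdot(\cP(k_j)\mathcal Y)_h|_{s=0}\big]_{l_j},
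\]
where $[\,\cdot\,]_{l_j}$ is the coefficient of $e^{il_jy}$. Subtract from \eqref{symb} the terms $e_j\ell_j(\xi)/(i(\xi-\xi_j))$ and their mirror images at $-k_j$. This leaves a bounded holomorphic symbol $K(\xi)$.

We use the same letters for the corresponding Fourier multipliers in $x$. By Plancherel's theorem, $K$ is bounded with the weights $e^{\pm2\beta x}$. By a partition of unity, it is then bounded for $\|\cdot\|_0$ and $\|\cdot\|_\beta$. The operators $\ell_j$ have Gaussian kernels, so they are smoothing and bounded for every exponential weight.

Write $\cE B=2\re\sum_jB_je_j$ and $\Lambda=\operatorname{diag}(\xi_j)$. Then $w=\cE B+K(\mathcal Y,f)$ solves \eqref{lin} on every interval where $B'=i\Lambda B+\ell(\mathcal Y,f)$. For compactly supported data this follows by Fourier inversion along $\im\xi=-\beta$, since two choices of $B$ differ by a linear wave. Bounded data follow by truncation.

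\paragraph{Fixed point.} Let $\chi$ be a smooth function equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. Given $w$ and $b\in\CC^3$ with $|b|\leq5\rho$, solve
\be
B'=i\Lambda B+\chi(|B|/\rho)\,\ell\cN(w),\qquad B(0)=b.
\label{Beq}
\ee
Since $i\Lambda$ is skew-Hermitian, $|B|\leq5\rho$ for all $x$. For a large constant $C_0$ and small $\rho$, the map $w\mapsto\cE B+K\cN(w)$ therefore preserves the ball $\|w\|_0\leq C_0\rho$, which is complete for $\|\cdot\|_\beta$. The last term of \eqref{Beq} has Lipschitz constant $O(\rho)\ll\beta$ in $B$. By Gronwall's inequality and \eqref{Nest}, the map is a contraction for $\|\cdot\|_\beta$ with constant $O(\rho)$. Its fixed point $w_b$ is Lipschitz in $b$, and it solves \eqref{WW} wherever $|B|<4\rho$.

Uniqueness gives the symmetries (a), as well as $w_b(x_0+\cdot)=w_{B(x_0)}$. So $B$ solves an autonomous Lipschitz equation, whose vector field for $|b|\leq4\rho$ is $i\Lambda b+(\ell\cN(w_b))(0)$. By Sobolev embedding, $\eta$, $\nabla\eta$ and $u$ are Lipschitz functions of $B(x)$.

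Put $w^0_b=\cE e^{i\Lambda x}b$, and let $\cN_2$ be the quadratic part of $\cN$. In $\|\cdot\|_\beta$, the difference $w_b-w_b^0$ is $O(\rho^2)$, with Lipschitz constant $O(\rho)$ in $b$. In $\|\cdot\|_{2\beta}$, the difference $\cN(w_b)-\cN_2(w_b^0)$ is then $O(\rho^3)$, with Lipschitz constant $O(\rho^2)$. The vector field is thus $i\Lambda b+(\ell\cN_2(w^0_b))(0)$, plus a remainder as in (b).

\paragraph{Expansions.} Let $|b|\leq2\rho$. The cutoff acts only at distances $|x|\geq1/(C\rho)$, so its effect in $\|\cdot\|_\beta$ is smaller than any power of $\rho$. We claim that, for $j=1,2,3$, both $w_b$ and $B'$ equal polynomials of degree at most $j$ in $B(x),\bar B(x)$, up to errors $O(\rho^{j+1})$. The coefficients are smooth and independent of $\rho$. The error in $w_b$ is measured in $\|\cdot\|_\beta$, and that in $B'$, with any fixed number of derivatives, in the same weight.

The case $j=1$ is clear. Given the case $j$, the expression $\cN(w_b)$ is a polynomial with terms of degrees $2$ to $j+1$, up to $O(\rho^{j+2})$. Consider one term $M(x)\,a(y,s)$, where $M$ is a monomial whose wave vector has first component $\xi_M$. Write
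\[
K(\xi)a=K(\xi_M)a+(\xi-\xi_M)K_1(\xi)a.
\]
The symbol $K_1(\xi)a$ is holomorphic in the strip, is smooth in $(y,s)$, and obeys the same bounds as $K(\xi)a$. By the induction hypothesis, $(-i\partial_x-\xi_M)M$ is a sum of monomials of higher degree, up to $O(\rho^{j+2})$. Repeating this step finitely many times expands $K\cN(w_b)$. The same argument expands $\ell\cN(w_b)$, and the claim follows.

\paragraph{Normal form.} By rotation symmetry, the wave vector of every monomial in $B_j'$ has second component $l_j$. If its first component differs from $\xi_j$, the usual Poincar\'e transformation removes it. Doing this in degrees two and three defines coordinates $A=B+O(|B|^2)$. The change is polynomial, commutes with the symmetries, and preserves the bounds on the remainder.

The surviving quadratic terms are those displayed in (b). By the definition of $\ell_j$, their coefficients are $i/m_j$ times the second-order forcing of $m\eta$ at $k_j$. Flattening only redefines the second-order potential, so this forcing is the number $\Gamma$ of \eqref{bound}--\eqref{Gamma}.

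Finally, substitute the cubic polynomials in the equations. The residuals at $x=0$ are independent of $\rho$ and are $O(\rho^4)$ on $|A|\leq\rho$, so they vanish through degree three. Inserting $s=(z-\eta)/(1+\eta/h)$ and expanding the smooth coefficients gives (c).\hfill$\blacksquare$

\end{document}
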